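# Nonsmoothable 4-manifolds are not CW complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a topological 4-manifold is homeomorphic to a CW complex if and only if it is smoothable. In particular, Freedman's $E_8$ manifold has no CW structure. This answers negatively the question of whether every closed topological manifold is a CW complex.

## 1. Introduction

Every closed topological manifold of dimension other than four is homeomorphic to a CW complex. This follows from triangulation in dimensions at most three [Mo], from Kirby–Siebenmann in dimensions at least six [KS], and from Quinn in dimension five [Qu]. The four-dimensional case has remained open; see [Man, §2.2] and [FNOP].

The best previous results in dimension four are as follows.

- Connected noncompact 4-manifolds are smoothable [Qu; FQ, §8.2], so they are CW complexes.
- A compact 4-manifold has the homotopy type of a finite complex [KS]. Freedman and Zuddas [FZ] showed that its homeomorphism type can be specified by finite data.
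- Nonsmoothable 4-manifolds have no handle decompositions [FQ, §9.2].
- Casson proved that the $E_8$ manifold is not a simplicial complex [AM]. By the Poincaré conjecture, the same holds for every nonsmoothable 4-manifold.

The last two arguments do not apply to CW complexes. Attaching maps are arbitrary continuous maps, so cells come with neither links nor product neighbourhoods.

**Theorem A.** *A topological 4-manifold, with or without boundary, is homeomorphic to a CW complex if and only if it is smoothable.*

We make no assumption on the attaching maps, and the boundary need not be a subcomplex. Theorem A follows from a more precise statement.

**Theorem B.** *Let $f:N\to X$ be a continuous map from a closed, possibly empty, 3-manifold to a finite CW complex. Suppose that the mapping cylinder of $f$ is a topological 4-manifold with boundary $N$. Then it is homeomorphic to a smooth handlebody with exactly one $k$-handle for each $k$-cell of $X$.*

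Earlier results in this direction are the tameness theorems for complexes with mapping cylinder neighbourhoods, due to Nicholson in 3-manifolds [Ni] and to Bryant and Lacher for 1-complexes in $S^4$ [BL].

**Corollary C.** *A closed topological manifold fails to be homeomorphic to a CW complex exactly when it is a nonsmoothable 4-manifold.*

Examples are the $E_8$ manifold and the fake $\mathbb{CP}^2$ of [Fr]. Another is $E_8\# E_8$, which is nonsmoothable by [Do] although its Kirby–Siebenmann invariant vanishes. Theorem A also shows that Freedman's compact contractible manifold bounded by the Poincaré sphere is not a CW complex.

**Method and credit.** The plan resembles that of [FZ]. There a 4-manifold is recovered from a smooth piece by cutting along a 3-sphere and capping with a ball. The sphere is found by correcting flow lines with an isotopy until they form a product. That isotopy takes place in a four-dimensional level and uses Casson towers, so the sphere is only topologically flat.

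We work with the flow lines of a mapping cylinder. We straighten them over one cell at a time and split off a handle, until only cones on 3-spheres remain. Our levels are three-dimensional, so Casson towers are not needed and the outcome is smooth.

Lemma 2 is modelled on finiteness arguments of McMillan [Mc] and Wright [Wr]. Lemma 8 is related to Husch's approximation theorem for closed 3-manifolds [Hu]. Lemma 9 uses the wrapping form of Kirby's torus trick, due to Edwards and Siebenmann. The paths of charts in §5 are controlled homeomorphisms in the sense of [HTW].

## 2. Conventions and quoted results

Manifolds are Hausdorff and second countable. Submanifolds of 3-manifolds are PL unless stated otherwise. We use the following results.

**(Q1) Moise–Bing** [Mo; Bi; FQ, §9.2]. Every 3-manifold has a PL and a smooth structure. A locally flat embedding of a compact smooth 3-manifold in a closed smooth 3-manifold is ambient isotopic to a smooth embedding. Hence a topological 4-dimensional handlebody is homeomorphic to a smooth one with the same numbers of handles.

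**(Q2) Perelman and Alexander** [MT; Mo]. A compact simply connected 3-manifold bounded by zero, one or two spheres is $S^3$, $D^3$ or $S^2\times I$, respectively. Any two spheres in the interior of $D^3$ are ambient isotopic rel boundary. So are any two spheres in the interior of $S^2\times I$ that separate its boundary components.

**(Q3) Loop theorem** [He]. A boundary component of a 3-manifold that is not $\pi_1$-injective has a compressing disc. A closed two-sided surface can be compressed finitely many times so that all its components become $\pi_1$-injective. The $\pi_1$-image of each resulting component is conjugate into that of an original component.

**(Q4) Kneser–Haken** [Mat, Chapters 3 and 4]. Let $Q$ be a compact 3-manifold triangulated with $t$ tetrahedra. A closed surface in $\operatorname{int}Q$ can be made normal by finitely many moves of three kinds:

- ambient isotopy;
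- surgery along a disc meeting the surface exactly in its boundary;
- deletion of a sphere bounding a ball whose interior misses the surface.

When $Q$ is cut along a closed normal surface, all but at most $6t$ of the pieces are $I$-bundles over closed surfaces.

**(Q5) Waldhausen** [Wa], with [Mo]. Every homeomorphism of the 3-torus is isotopic to the linear automorphism with the same action on $\pi_1$.

**(Q6) Armentrout–Siebenmann** [Ar; Si], with (Q2). A proper cell-like map from a 3-manifold without boundary onto $\mathbb R^3$ is a uniform limit of homeomorphisms. A proper map to $\mathbb R^3$ is cell-like if the preimage of every open ball is contractible.

**(Q7) Carathéodory** [Po, Theorem 2.1]. The Riemann map onto a bounded simply connected plane domain with locally connected boundary extends continuously to the closed disc.

For a proper map $p:P\to B$ of locally compact separable metric spaces, put
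$$\operatorname{Map}(p)=\big(P\times[0,1]\sqcup B\big)/\big((x,1)\sim p(x)\big).$$
We identify $P$ with $P\times\{0\}$. Let $r:\operatorname{Map}(p)\to B$ be the retraction $r[x,t]=p(x)$. Let $\operatorname{ht}[x,t]=t$, with $\operatorname{ht}=1$ on $B$. By properness, for $y\in B$,
$$m_i\to y\quad\Longleftrightarrow\quad r(m_i)\to y\ \text{ and }\ \operatorname{ht}(m_i)\to1. \tag{1}$$

Call $p$ **admissible** if $P$ is a 3-manifold without boundary and $\operatorname{Map}(p)$ is a 4-manifold with boundary $P$. Write $P_U=p^{-1}(U)$. If $p$ is admissible and $U$ is open, then $P_U\to U$ is admissible.

## 3. Local algebraic topology

In this section $p:P\to B$ is admissible, and $B$ is $[0,\infty)$, $\mathbb R$, $\mathbb R^2$ or $\mathbb R^3$. An open subset of $B$ is **basic** if it is homeomorphic to a Euclidean space or to $[0,\infty)$.

**Lemma 1.** *The manifold $P$ is orientable. For basic $U$ there are isomorphisms $\widetilde H_i(P_U)\cong H_c^{3-i}(U)$, natural under inclusion.*

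*Proof.* The boundaryless 4-manifold $W_U=r^{-1}(U)\setminus P$ deformation retracts to $U$, so it is contractible. Moreover $W_U\setminus U=P_U\times(0,1)$. Orienting $W_B$ orients $P$ and every $W_U$. Alexander duality gives
$$\widetilde H_i(P_U)\cong H_{i+1}(W_U,W_U\setminus U)\cong H_c^{3-i}(U).\qquad\square$$

If $B=\mathbb R^3$, it follows that $P$ has two components, and each meets $P_U$ in an acyclic set when $U$ is basic. In the other cases $P$ is connected. Let $P^\circ$ denote any component of $P$, and put $P^\circ_U=P^\circ\cap P_U$. For basic $U$ we have:

- $P_U^\circ$ is nonempty and connected.
- If $B\ne\mathbb R^2$, then $H_1(P_U^\circ)=0$.
- If $B=\mathbb R^2$, then $P_U$ has the homology of a circle, and $H_1(P_U)\to H_1(P)$ is an isomorphism.

Each fibre of $p|P^\circ$ is a nested intersection of continua, so it is nonempty and connected. Since this map is closed, preimages of connected sets are connected. For connected open $U$, the map $\pi_1(P_U^\circ)\to\pi_1(U)$ is onto: cover a loop by a chain of convex sets and join points in their connected preimages.

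In every case $H_1(P;\mathbb Z/2)=0$ or $H_2(P;\mathbb Z/2)=0$. Thus every closed connected surface in $P^\circ$ separates it, and is two-sided and orientable.

Let $U\subset B$ be connected and open. Call a convex open set $V\subset U$ **good for $U$** if $\pi_1(P_V^\circ)\to\pi_1(P_U^\circ)$ has abelian image. Let $Z_U$ be the set of points of $U$ that lie in no good set.

**Lemma 2.** *The set $Z_U$ meets each compact subset of $U$ in a finite set.*

*Proof.* Let $\mathcal G$ be the class of free products of free groups and closed orientable surface groups. It is closed under subgroups by the Kurosh theorem. A group in $\mathcal G$ with cyclic abelianization is cyclic.

Given a compact $C\subset U$, choose a compact 3-manifold $Q\subset P_U^\circ$ containing $P_C^\circ$ in its interior. Triangulate $Q$ with $t$ tetrahedra. Call a compact 3-manifold $K\subset\operatorname{int}Q$ *simple* if, for each component $K'$, the map $\pi_1(K')\to\pi_1(Q)$ factors through a group in $\mathcal G$.

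Suppose $y_1,\dots,y_n\in C\cap Z_U$ are distinct and $n>6t$. Choose disjoint compact connected manifold neighbourhoods $K_i\subset\operatorname{int}Q$ of their fibres in $P^\circ$. Normalize $\bigcup\partial K_i$ by (Q4), changing the $K_i$ accordingly.

A surgery either adds a 2-handle to some $K_i$ or removes a 1-handle from it. A deletion either fills in a ball or discards a ball component. The $K_i$ remain disjoint. If $K_i$ is simple after a move, it was simple before. This is clear when $K_i$ grows or loses a ball component. When a 1-handle is removed, it follows from van Kampen's theorem, because $\mathcal G$ contains $\mathbb Z$ and is closed under free products.

At the end, some $K_i$ is a possibly empty union of $I$-bundles over closed surfaces. These surfaces embed in $P$, so they are orientable. Hence the original $K_i$ was simple.

Choose a convex open neighbourhood $V\subset U$ of $y_i$ with $P_V^\circ\subset K_i$. Since $H_1(P_V^\circ)$ is cyclic, the image of $\pi_1(P_V^\circ)$ in any group of $\mathcal G$ is cyclic. Thus $V$ is good for $U$, a contradiction. $\square$

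**Lemma 3.**

*(a) If $B\neq\mathbb R^2$, then $P_U^\circ$ is simply connected for every basic $U$.*

*(b) Let $B=\mathbb R^2$, let $U$ be connected and open, and let $U'\subset U\setminus Z_U$ be an open disc or annulus. Then $\pi_1(P_{U'})\to\pi_1(P_U)$ has abelian image.*

*Proof.* We first make an observation. Let $a:A\to U'$ be a map from a manifold to an open subset of $B$, such that nonempty convex open sets have nonempty connected preimages. Suppose a covering of $A$ is trivial over $a^{-1}(V)$ for all $V$ in some open cover of $U'$. Then it is pulled back from a covering of $U'$. Indeed, for small convex sets $V'\subset V$, restriction is a bijection from the sheets over $a^{-1}(V)$ to the sheets over $a^{-1}(V')$. These sets of sheets define the covering of $U'$.

(a) Put $Z=Z_U$. If $V$ is good, then $\pi_1(P_V^\circ)\to\pi_1(P_U^\circ)$ is trivial, because $H_1(P_V^\circ)=0$. By Lemma 2, the components of $U\setminus Z$ are simply connected. By the observation, the universal covering of $P_U^\circ$ is trivial over $P_{U\setminus Z}^\circ$.

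The manifold $W_U\setminus Z$ is the union of the open sets
$$O_1=P_U^\circ\times(0,1),\qquad O_2=W_U\setminus\big(Z\cup (P_Z^\circ\times(0,1))\big).$$
Their intersection is $P^\circ_{U\setminus Z}\times(0,1)$. So the universal covering of $O_1$ glues to a trivial covering of $O_2$.

But $W_U\setminus Z$ is simply connected, being a contractible 4-manifold minus a closed discrete set. Hence the glued covering is trivial, and $O_1$ is simply connected.

(b) Let hats denote preimages in the infinite cyclic cover of $P$. For convex open $V$, the space $\widehat P_V$ is connected, and its fundamental group is the commutator subgroup of $\pi_1(P_V)$. So the universal covering of $\widehat P_U$ is trivial over $\widehat P_V$ when $V$ is good. By the observation, its restriction to $\widehat P_{U'}$ is pulled back from $U'$.

A commutator of loops in $P_{U'}$ lifts to a loop in $\widehat P_{U'}$. Its projection to $U'$ is null-homotopic, since $\pi_1(U')$ is abelian. It therefore lifts to a closed loop in the universal covering of $P_U$. $\square$

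## 4. Admissible maps to the plane

Let $p:P\to\mathbb R^2$ be admissible. Fix a map $\theta:P\to S^1$ inducing an isomorphism $H_1(P)\to\mathbb Z$, which we also call $\theta$. For a loop in $P\setminus p^{-1}(c)$, let $w_c$ be the winding number of its image about $c$.

**Lemma 4.** *Let $D_0,D_1\subset\mathbb R^2$ be closed discs with $D_0\subset\operatorname{int}D_1$, and let $c\in\operatorname{int}D_0$. There is a compact connected 3-manifold $Y$ with*
$$p^{-1}(D_0)\subset\operatorname{int}Y\subset Y\subset p^{-1}(\operatorname{int}D_1),$$
*such that $T=\partial Y$ is a torus and $(\theta,w_c):H_1(T)\to\mathbb Z^2$ is an isomorphism. In particular, $T$ is $\pi_1$-injective in $P\setminus\operatorname{int}Y$.*

*Proof.* Let $A=\operatorname{int}D_1\setminus D_0$. By Lemma 2 there is a thinner concentric annulus $A'=\operatorname{int}D_1'\setminus D_0'\subset A$ missing $Z_A$. Let $S\subset P_{A'}$ be the boundary of a compact manifold neighbourhood of $p^{-1}(D_0')$ in $p^{-1}(\operatorname{int}D_1')$.

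Compress $S$ in $P_A$ as in (Q3). By Lemma 3(b), all resulting components have abelian fundamental group. They are therefore spheres or tori.

A path from $p^{-1}(D_0)$ to $p^{-1}(\mathbb R^2\setminus\operatorname{int}D_1)$ has odd intersection with $S$, and compression preserves this parity. Hence some resulting component $T$ separates these two connected sets. Since $H_2(P)=0$, it bounds a compact connected manifold $Y$. The second set is closed and noncompact, so it lies outside $Y$. This gives the inclusions.

Put $Y^c=P\setminus\operatorname{int}Y$. By §3 there is a loop $\alpha$ in $Y$ with $\theta=1$. There are also loops $\alpha',\gamma$ in $Y^c$ with $(\theta,w_c)=(1,0)$ and $(0,1)$, respectively. In the Mayer–Vietoris sequence
$$H_1(T)\to H_1(Y)\oplus H_1(Y^c)\to H_1(P),$$
the pairs $(\alpha,\alpha')$ and $(0,\gamma)$ come from $H_1(T)$. Thus $(\theta,w_c):H_1(T)\to\mathbb Z^2$ is onto. So $T$ is a torus and this map is an isomorphism. It factors through $H_1(Y^c)$, which gives the last assertion. $\square$

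**Lemma 5.** *Let $Y\subset P$ be a compact connected 3-manifold bounded by a torus that is $\pi_1$-injective in $P\setminus\operatorname{int}Y$. If the image of $\pi_1(Y)$ lies in an infinite cyclic subgroup of $\pi_1(P)$, then $Y$ is a solid torus.*

*Proof.* If the torus were $\pi_1$-injective on both sides, it would be $\pi_1$-injective in $P$, contrary to the hypothesis. So it has a compressing disc in $Y$. Cutting along the disc gives a connected $Y'\subset Y$ bounded by a sphere.

The group $\pi_1(Y')$ is a free factor of $\pi_1(P)$, so the hypothesis makes it trivial or infinite cyclic. Since $P\setminus\operatorname{int}Y'$ is connected and noncompact, $H_3(P,Y')=0$. Hence $H_2(Y')$ injects into $H_2(P)=0$. As $\chi(Y')=1$, we get $b_1(Y')=0$.

Thus $Y'$ is simply connected, and it is a ball by (Q2). Since $Y$ is orientable, it is a solid torus. $\square$

**Proposition 6.** *There is a closed discrete set $Z\subset\mathbb R^2$ such that $\pi_1(P_V)\cong\mathbb Z$ for every open $V\subset\mathbb R^2\setminus Z$ homeomorphic to $\mathbb R^2$.*

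*Proof.* Take $Z=Z_{\mathbb R^2}$. By Lemmas 1 and 3(b), the image of $\pi_1(P_V)$ in $\pi_1(P)$ is infinite cyclic. By Lemmas 4 and 5, every compact subset of $P_V$ lies in a solid torus in $P_V$. So $\pi_1(P_V)$ is abelian, and equals $H_1(P_V)\cong\mathbb Z$. $\square$

Exceptional points do occur, for example at the locally knotted points of a PL surface.

## 5. Straightening the flow lines

We use the maximum norm for estimates in $\mathbb R^k$, and write $\operatorname{pr}$ for projection to $\mathbb R^k$.

**Proposition 7.** *Let $p:P\to B$ be admissible.*

*(a) Suppose $B=\mathbb R^k$ with $1\le k\le3$. If $k=2$, suppose also that $\pi_1(P)\cong\mathbb Z$. Then there is a homeomorphism $\Theta:D^{4-k}\times\mathbb R^k\to\operatorname{Map}(p)$ with $|r\Theta-\operatorname{pr}|$ bounded.*

*(b) If $B=[0,\infty)$, then $\operatorname{Map}(p)$ is homeomorphic to a closed half-space.*

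Define a model $q:P_0\to B$. In (a) it is $\operatorname{pr}:S^{3-k}\times\mathbb R^k\to\mathbb R^k$. In (b) it is the norm $\mathbb R^3\to[0,\infty)$. A **$\delta$-chart** is a homeomorphism $g:P_0\to P$ with $|pg-q|\le\delta$. We will prove the following statement.

$(*)$ *There is an isotopy $g_t:P_0\to P$, $0\le t<1$, such that $\sup|pg_t-q|$ is bounded in $t$ and tends to $0$ as $t\to1$.*

This implies Proposition 7. By (1), the map $[x,t]\mapsto[g_t(x),t]$ extends by the identity of $B$ to a homeomorphism $\operatorname{Map}(q)\to\operatorname{Map}(p)$. In (a), $\operatorname{Map}(q)=D^{4-k}\times\mathbb R^k$, and the required bound holds. In (b), the map $[x,t]\mapsto((1-t)x,\ t(1+|x|))$ is a proper continuous bijection from $\operatorname{Map}(q)$ to $\mathbb R^3\times[0,\infty)$.

### 5.1. The line and the ray

Let $[y-\eta,y+\eta]\subset B$. There is a sphere over $(y-\eta,y+\eta)$ separating $\{p\le y-\eta\}$ from $\{p\ge y+\eta\}$. To find it, take a generic level surface of a PL approximation to $p$. Compress it in $P_{(y-\eta,y+\eta)}$, which is simply connected by Lemma 3(a). Then select a component by parity, as in Lemma 4.

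Two such spheres over disjoint intervals cobound a compact region. It lies over the smallest interval containing both intervals. It is simply connected by van Kampen's theorem, so it is $S^2\times I$. In the ray case, each sphere likewise bounds a ball over $[0,y+\eta)$.

Put $d_n=2^{-n}$. Choose such a sphere $S_{n,j}$ for $y=jd_n$ and $\eta=d_n/10$. Here $j\in\mathbb Z$ for the line and $j\ge1$ for the ray. Call a homeomorphism $P_0\to P$ *$n$-adapted* if it carries $q^{-1}(jd_n)$ to $S_{n,j}$ for all $j$. It is then a $2d_n$-chart. Gluing the product regions successively gives a $0$-adapted homeomorphism.

We pass from an $n$-adapted homeomorphism to an $(n+1)$-adapted one by two isotopies.

First choose auxiliary spheres with $y=(j\pm\frac14)d_n$ and $\eta=d_n/10$. They bound pairwise disjoint product regions. The $j$th region contains $S_{n,j}$ and $S_{n+1,2j}$, and each of these separates its boundary components. By (Q2), an isotopy supported in these regions carries every $S_{n,j}$ to $S_{n+1,2j}$.

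Next work in the regions cut out by the spheres $S_{n+1,2j}$. By (Q2), an isotopy fixing these spheres carries the image of each $q^{-1}((2j+1)d_{n+1})$ to $S_{n+1,2j+1}$.

The two isotopies change $p$ by at most $d_n$ and $2d_n$. All intermediate maps are therefore $5d_n$-charts. Concatenating over $n$ proves $(*)$ for the line and the ray.

### 5.2. Existence of charts for $k=2,3$

**Lemma 8.** *In Proposition 7(a) with $k=2$ or $3$, there is a $\delta$-chart for every $\delta>0$.*

*Proof.* Let $k=3$. By Lemmas 1 and 3(a), $P_U^\circ$ is contractible for every open ball $U$. Apply (Q6) to each of the two components of $P$.

Let $k=2$. After rescaling $p$, it suffices to construct a $2$-chart. Let $\Gamma\subset\mathbb R^2$ be the unit square grid. For an edge or square $\sigma$, let $\sigma^+$ be its open $\frac14$-neighbourhood.

*Step 1: tori.* To a vertex $v$ associate the square $v+[-\frac15,\frac15]^2$. To the edge $[0,1]\times\{0\}$ associate the rectangle $[\frac1{10},\frac9{10}]\times[-\frac1{20},\frac1{20}]$. Treat the other edges by translation and rotation.

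Let $A_v$ and $A_e$ be the open $\frac1{100}$-neighbourhoods of the boundaries of these figures. The $A_v$ are pairwise disjoint, as are the $A_e$. The set $A_v\cap A_e$ is empty unless $v\in e$, and then it consists of two small squares.

Lemma 4 gives tori $T_v=\partial Y_v$ over $A_v$ and $T_e$ over $A_e$. Put them in general position. The $Y_v$ are disjoint, and they are solid tori by Lemma 5.

A curve of $T_v\cap T_e$ has winding number zero in both annuli. By Lemma 4, either it has $\theta=0$ and is inessential in both tori, or it has $\theta=\pm1$ and is essential in both.

If $v\in e$, then $T_v\cap T_e$ contains an essential curve. Otherwise $T_e\setminus T_v$ would contain a loop whose image winds once around $A_e$. Such a loop passes over both ends of the rectangle. It therefore has points inside and outside $Y_v$, which is impossible.

*Step 2: annuli.* Let $e$ have endpoints $v,v'$. The essential intersection curves cut $T_e$ into annuli. One of these, $L_e$, has one boundary curve on $T_v$ and the other on $T_{v'}$. The $L_e$ are disjoint, and their interiors meet the vertex tori only in curves with $\theta=0$.

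Take such a curve that is innermost on a vertex torus. It bounds a disc $\Delta$ there whose interior misses all the annuli. It also bounds a disc in the annulus $L_e$ containing it. Replace the latter disc by $\Delta$, and push slightly off the torus. This reduces the number of intersection curves and keeps the annuli embedded and disjoint.

Repeating this changes each annulus only finitely often. At the end, the interiors of the $L_e$ miss all vertex tori, and $p(L_e)\subset A_e\cup A_v\cup A_{v'}$. Since $L_e$ joins two different vertex tori, its interior lies outside all the solid tori.

The four boundary curves on $T_v$ have $\theta=\pm1$, so they are parallel longitudes of $Y_v$. Identify $Y_v$ with $S^1\times D^2$ so that they have the form $S^1\times\{\text{point}\}$. Extend the annuli radially to the core. Parametrizing the cores with $\theta=1$ and extending over the annuli gives a proper embedding onto a subpolyhedron,
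$$g:S^1\times\Gamma\to P,\qquad pg(S^1\times e)\subset e^+.$$

Put $\beta(x)=\theta(g(1,x))\in S^1$, and replace $g(a,x)$ by $g(a\beta(x)^{-1},x)$. Now every loop in $g(\{1\}\times\Gamma)$ has $\theta=0$.

*Step 3: squares.* For a square $s$ of the grid, let $T_s=g(S^1\times\partial s)$. Since $H_2(P_{s^+})=0$, this torus bounds a compact connected manifold $R_s\subset P_{s^+}$.

The set $g(S^1\times(\Gamma\setminus\partial s))$ is connected, misses $T_s$, and has noncompact closure. It therefore misses $R_s$. So $\operatorname{int}R_s$ is a component of $P\setminus g(S^1\times\Gamma)$. Different squares give different components, because their frontiers differ.

The $R_s$ form a locally finite family. Along each open edge annulus, the two adjacent $R_s$ fill both sides. Thus their union is open and closed in the complement of the vertex circles. That complement is connected, so $\bigcup R_s=P$.

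Let $c$ be the centre of $s$. The set $P\setminus\operatorname{int}R_s=\bigcup_{s'\ne s}R_{s'}$ misses $p^{-1}(c)$. On $S^1\times\partial s$, the straight-line homotopy from $pg$ to $\operatorname{pr}$ misses $c$. Hence $(\theta,w_c)$ is an isomorphism on $H_1(T_s)$, and $T_s$ is $\pi_1$-injective in $P\setminus\operatorname{int}R_s$.

By Lemma 5, $R_s$ is a solid torus. The map $\theta:H_1(R_s)\to\mathbb Z$ is onto, so it is an isomorphism. Therefore $g(\{1\}\times\partial s)$ is a meridian, and $g$ extends to a homeomorphism $S^1\times s\to R_s$. Together these extensions form a $2$-chart. $\square$

### 5.3. Joining the charts

Call a homeomorphism $u$ of $S^{3-k}\times\mathbb R^k$ **$\delta$-bounded** if $|\operatorname{pr}u-\operatorname{pr}|\le\delta$. Call an isotopy *bounded* if one such bound holds at all times.

**Lemma 9.** *For $k=2,3$, every $\delta$-bounded homeomorphism is isotopic through $\delta$-bounded homeomorphisms to a $0$-bounded one.*

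*Proof.* For $0<\lambda\le1$, let $u^\lambda$ be the conjugate of $u$ by $(a,x)\mapsto(a,\lambda x)$. It is $\lambda\delta$-bounded. When $k=3$, letting $\lambda\to0$ gives the required isotopy. This is the Alexander trick.

Let $k=2$. It suffices to find any bounded isotopy from $u$ to a $0$-bounded homeomorphism. Indeed, we may first move from $u$ to $u^\lambda$ with $\lambda$ small, and then follow the conjugated isotopy.

Let $x$ be one coordinate of $\mathbb R^2$. We claim that $u$ is boundedly isotopic to a homeomorphism commuting with a nonzero translation in $x$.

Choose units so that $u^{\pm1}$ changes $x$ by at most $1$. Homeomorphisms of $\mathbb R$ act on $S^1\times\mathbb R^2$ through this coordinate. Let $\tau(x)=x+10$. Choose increasing homeomorphisms $\rho,\kappa$ of $\mathbb R$ such that:

- $\rho$ is the identity for $x\le-4$ and equals $\tau$ for $x\ge-3$;
- $\kappa$ is supported in $[-6,3]$, and $\kappa(-5)=2$.

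Then $u_1=\rho u\rho^{-1}$ equals $u$ on $\{x\le-5\}$ and $\tau u\tau^{-1}$ on $\{x\ge8\}$. Hence
$$u_2=u\kappa u^{-1}u_1\kappa^{-1}$$
equals $u$ on $\{x\le2\}$ and $\tau u\tau^{-1}$ on $\{x\ge8\}$.

Define $\hat u=\tau^nu_2\tau^{-n}$ on $\{10n\le x\le10n+10\}$, for $n\in\mathbb Z$. These maps agree on overlaps. Their images are the successive regions between the translates $\tau^nu(\{x=0\})$. So $\hat u$ is a bounded homeomorphism commuting with $\tau$, and $\hat u=u$ on $\{|x|\le2\}$.

Thus $\hat u^{-1}u$ is a product of bounded homeomorphisms supported in $\{x\ge2\}$ and $\{x\le-2\}$. Conjugating them by translations tending to $+\infty$ and $-\infty$, respectively, gives a bounded isotopy to the identity. This proves the claim.

If $u$ commutes with a translation in the other coordinate, so does $\hat u$. Applying the claim twice, we may assume that $u$ commutes with a lattice $\Lambda$ of translations. It then descends to the 3-torus $S^1\times(\mathbb R^2/\Lambda)$.

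By (Q5), the induced map is isotopic to a linear map. That linear map covers the identity of $\mathbb R^2/\Lambda$, because $u$ commutes with $\Lambda$. Lift the isotopy, starting at $u$. The lift commutes with $\Lambda$, so it is bounded by compactness. Its final map covers a translation of $\mathbb R^2$, which a further bounded isotopy removes. $\square$

We can now prove $(*)$ for $k=2,3$. By Lemma 8, choose $2^{-n}$-charts $g_n$ for $n\ge0$. The map $g_n^{-1}g_{n+1}$ is $2^{1-n}$-bounded. Let $u_s$ be an isotopy given by Lemma 9, from this map to a $0$-bounded map $v$.

Then $g_nu_sv^{-1}$ joins $g_{n+1}v^{-1}$ to $g_n$ through $(3\cdot2^{-n})$-charts. Replace $g_{n+1}$ by $g_{n+1}v^{-1}$, which is still a $2^{-n-1}$-chart, and continue inductively. Concatenating the reversed paths proves $(*)$. This completes the proof of Proposition 7. $\square$

## 6. Removing a cell

Let $f:N\to X$ be admissible, where $X$ is a compact metric space. Put $M=\operatorname{Map}(f)$. Let $O\subset X$ be open, and put $X'=X\setminus O$ and $E=r^{-1}(O)$.

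The next lemma splices new flow lines in $E$ to the old flow lines outside $E$.

**Lemma 10.** *Let $h\subset E$ be compact, possibly empty. Suppose that the closure $E_0$ of $E\setminus h$ in $E$ is a 4-manifold. Let $\Psi:\partial E_0\times[0,1)\to E_0$ be a homeomorphism with $\Psi(x,0)=x$, and suppose that:*

*(i) $r\Psi$ extends to a continuous map $\psi:\partial E_0\times[0,1]\to X$ with $\psi(\partial E_0\times\{1\})\subset X'$;*

*(ii) $\operatorname{diam}\psi(\{x\}\times[0,1])\to0$ as $x$ leaves compact subsets of $\partial E_0$.*

*Then $M_0=\overline{M\setminus h}$ is homeomorphic to $\operatorname{Map}(f')$ for an admissible map $f':N'\to X'$.*

*Proof.* The space $M_0$ is the union of its open subsets $M\setminus h$ and $E_0$. It is therefore a compact manifold, with boundary $N'=(N\setminus E)\cup\partial E_0$. Define $f'=f$ on $N\setminus E$, and $f'(x)=\psi(x,1)$ on $\partial E_0$.

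Choose a continuous $\sigma:X\to[0,1]$ with $\sigma^{-1}(1)=X'$ and $\sigma=0$ on $r(h)$. For $m\in M$, write $\sigma(m)=\sigma(r(m))$. Define an embedding $J:E\to E$, equal to the identity on $O$, by
$$J[x,t]=[x,\ \sigma(x)+(1-\sigma(x))t].$$
It preserves $r$ and fixes $h$. Hence $J(E_0)=\{m\in E_0:\operatorname{ht}(m)\ge\sigma(m)\}$, and
$$M_0\setminus X'=\{m\in M:\operatorname{ht}(m)<\sigma(m)\}\ \sqcup\ J(E_0). \tag{2}$$

The manifolds $N$ and $N'$ agree where $\sigma>0$. So we can define $G:N'\times[0,1]\to M_0$ by
$$G(x,t)=\begin{cases}[x,t],&t<\sigma(x),\\[2pt] J\Psi\!\left(x,\dfrac{t-\sigma(x)}{1-\sigma(x)}\right),&\sigma(x)\le t<1,\\[6pt] f'(x),&t=1.\end{cases}$$
The first two formulas match at $t=\sigma(x)<1$. Near a point $(x,t)$ with $x\notin E$ and $t<1$, only the first applies. Thus $G$ is continuous on $N'\times[0,1)$. By (2), it maps this set bijectively onto $M_0\setminus X'$.

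Now let $(x_i,t_i)\to(x,1)$, and put $m_i=G(x_i,t_i)$. We show that $r(m_i)\to f'(x)$. If $x\in\partial E_0$, this follows from (i).

Suppose instead that $x\in N\setminus E$. Terms with $x_i\notin E$ have $r(m_i)=f(x_i)$. The remaining $x_i$ leave every compact subset of $\partial E_0$. For these, both $r(m_i)$ and $r(x_i)$ lie in $\psi(\{x_i\}\times[0,1])$. Since $r(x_i)\to f(x)$, condition (ii) gives $r(m_i)\to f(x)=f'(x)$.

It follows that $\sigma(m_i)\to1$. For each $i$, either $\operatorname{ht}(m_i)=t_i$ or $\operatorname{ht}(m_i)\ge\sigma(m_i)$. So $\operatorname{ht}(m_i)\to1$, and (1) gives $m_i\to f'(x)$.

Thus $G$ and $f'$ are continuous. Together with the inclusion of $X'$, the map $G$ induces a continuous bijection $\operatorname{Map}(f')\to M_0$. By compactness it is a homeomorphism. It is the identity on $N'$, so $f'$ is admissible. $\square$

**Lemma 11.** *Suppose that $\chi:D^k\to X$ maps $\operatorname{int}D^k$ homeomorphically onto $O$ and maps $\partial D^k$ into $X'$. If $k=2$, suppose also that $\pi_1(f^{-1}(O))\cong\mathbb Z$. Then $M$ is obtained by attaching a $k$-handle to $\operatorname{Map}(f')$, for some admissible $f':N'\to X'$.*

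*Proof.* By invariance of domain, $k\le4$.

If $k=0$, then $E$ is open and closed in $M$, and is the cone on the closed 3-manifold $f^{-1}(O)$. Punctured conical neighbourhoods of the vertex are interleaved with punctured Euclidean neighbourhoods. So this 3-manifold is connected and simply connected. By (Q2), $E$ is a 4-ball, which is a 0-handle. Take $f'$ to be the restriction of $f$ over $X'$.

Let $k\ge1$. Identify $O$ with $\mathbb R^k$ using $\chi$ and a radial homeomorphism. Then $D^k$ is the compactification of $\mathbb R^k$ by directions. There is a homeomorphism
$$\Theta:D^{4-k}\times\mathbb R^k\to E\quad\text{with }|r\Theta-\operatorname{pr}|\text{ bounded}.$$
For $k\le3$ this is Proposition 7(a). For $k=4$, invariance of domain makes $O$ open in $M$, so $f^{-1}(O)=\varnothing$ and $E=O$.

Let $h$ be the image under $\Theta$ of $D^{4-k}$ times the closed unit ball. In polar coordinates, $\Theta$ identifies $E_0$ with $H\times S^{k-1}$, where $H=D^{4-k}\times[1,\infty)$.

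The manifold $H$ is homeomorphic to a closed half-space. Choose a homeomorphism $\omega:\partial H\times[0,1)\to H$ with $\omega(b,0)=b$, and put
$$\Psi((b,\xi),s)=(\omega(b,s),\xi).$$

As $(b,s)$ leaves compact subsets of $\partial H\times[0,1)$, the $[1,\infty)$-coordinate of $\omega(b,s)$ tends to infinity. A bounded error does not change limiting directions. Therefore $r\Psi((b,\xi),s)\to\chi(\xi)$ in $X$, uniformly in $\xi$.

Letting $s\to1$ gives (i), with $\psi((b,\xi),1)=\chi(\xi)$. Letting $b$ leave compact sets gives (ii). By Lemma 10, $M_0\cong\operatorname{Map}(f')$. In the coordinates $\Theta$, the set $h$ is a $k$-handle attached to $M_0$ along the locally flat submanifold $D^{4-k}\times S^{k-1}$ of its boundary. $\square$

**Lemma 12.** *Suppose that $O$ is a finite or countable disjoint union of open subsets $\ell_i$ of $X$. Suppose that each $\overline{\ell_i}=\ell_i\cup\{b_i\}$ is an arc with an endpoint $b_i\in X'$. If there are infinitely many, suppose that $\operatorname{diam}\ell_i\to0$. Then $M\cong\operatorname{Map}(f')$ for some admissible $f':N'\to X'$.*

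*Proof.* Take $h=\varnothing$. By Proposition 7(b), each $E_i=r^{-1}(\ell_i)$ is a closed half-space. Choose homeomorphisms $\Psi_i:\partial E_i\times[0,1)\to E_i$ with $\Psi_i(x,0)=x$, and let $\Psi$ be their union.

The map $r:E_i\to\ell_i$ is proper. Hence $r\Psi_i(x,s)\to b_i$ as $(x,s)$ leaves compact sets. This gives (i), and gives (ii) on each $\partial E_i$. For any $\varepsilon>0$, only finitely many $\ell_i$ have diameter at least $\varepsilon$. So (ii) holds on the union, and Lemma 10 applies. $\square$

## 7. Proofs of the main results

*Proof of Theorem B.* By (Q1), it suffices to construct a topological handle decomposition with the stated numbers of handles. We use induction on the number of cells. The empty complex is trivial.

Let $e$ be an open cell of maximal dimension $k$, with characteristic map $\chi:D^k\to X$. It is open in $X$. We must show that $\operatorname{Map}(f)$ is obtained by attaching one $k$-handle to the mapping cylinder of an admissible map to $X\setminus e$. For $k\ne2$, this is Lemma 11.

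Let $k=2$. Apply Proposition 6 over $e$ to obtain a closed discrete subset $Z$ of $\operatorname{int}D^2$. Choose an interior point outside $Z$ and outside the countably many lines through pairs of points of $Z$. Reparametrize $D^2$ conically about this point. We may then assume that $0\notin Z$ and that distinct points of $Z$ lie on distinct radii.

For $z\in Z$, let $a_z$ be the radial segment from $z$ to $\partial D^2$. These segments are disjoint and locally finite in $\operatorname{int}D^2$. Only finitely many are longer than any given positive number. Therefore
$$V=\operatorname{int}D^2\setminus\bigcup_{z\in Z}a_z$$
is open and star-shaped, and its boundary $\partial D^2\cup\bigcup a_z$ is locally connected.

By (Q7), there is a map $\phi:D^2\to\overline V$ taking the interior homeomorphically onto $V$ and the boundary into $\partial V$. By Proposition 6, $\pi_1(f^{-1}(\chi(V)))\cong\mathbb Z$. So Lemma 11 applies to $\chi\phi$. It shows that $\operatorname{Map}(f)$ is obtained by attaching a 2-handle to the mapping cylinder of an admissible map to
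$$X\setminus\chi(V)=(X\setminus e)\ \cup\ \bigcup_{z\in Z}\chi(a_z\cap\operatorname{int}D^2).$$

The half-open arcs in this union are disjoint and relatively open. Each converges to a point of $X\setminus e$. Their diameters tend to zero by uniform continuity of $\chi$. By Lemma 12, this mapping cylinder is homeomorphic to that of an admissible map to $X\setminus e$. This completes the induction. $\square$

*Proof of Theorem A.* Smooth manifolds are triangulable, so they are CW complexes.

Conversely, let the 4-manifold $M$ be a CW complex. Its components are subcomplexes, and its noncompact components are smoothable [FQ, §8.2]. So we may assume that $M$ is compact, and hence a finite complex.

Let $f:\partial M\to M$ be the inclusion. Then $\operatorname{Map}(f)$ is $M$ with an external collar. By the collar theorem, $f$ is admissible and $\operatorname{Map}(f)\cong M$. Theorem B shows that $M$ is smoothable. $\square$

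Corollary C follows from Theorem A and the results in other dimensions recalled in §1.
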